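\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Stable surjectivity of word maps]{Word maps on special unitary groups\\ are stably surjective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a nontrivial element of a free group. We prove that there is a constant $C=C(w)$ such that every $g\in\SU(n)$ with $\rank(g-1)\le n/C$ is a value of $w$. Hence every nontrivial word map is surjective on $\SU(\infty)$, which settles the stable form of a question of Larsen. Over the integers the situation is different: we give a word, not a proper power, which is not surjective on $\SL_n(\Z)$ for any $n\ge2$.
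\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be the free group on $\xi_1,\dots,\xi_k$ and let $w\in F$ be nontrivial. For any group $G$, substitution defines a \emph{word map} $G^k\to G$, whose image we denote by $w(G)$. A theorem of Borel~\cite{borel} says that this map is dominant when $G$ is a connected semisimple algebraic group. On a compact group, however, the image can be very small. Thom~\cite{thom} showed that every neighbourhood of the identity in $\SU(n)$ contains $w(\SU(n))$ for some nontrivial $w$.

Thom's words depend on $n$. In 2008 Larsen asked what happens when the word is fixed first (see~\cite{ST}, and~\cite{GKP} for a survey of the area): is
\begin{equation}\label{eq:larsen}
  w(\SU(n))=\SU(n)
\end{equation}
for all sufficiently large $n$? The closest positive results are the following.
\begin{enumerate}
\item Got\^o~\cite{goto} proved \eqref{eq:larsen} for the commutator and every $n$. Elkasapy and Thom~\cite{ET} proved it for infinitely many $n$ whenever $w$ is a two-variable word outside the second derived subgroup $F''$.
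\item Hui, Larsen, and Shalev~\cite{HLS} proved that, for arbitrary $w\neq 1$ and large $n$, each element of $\SU(n)$ is a product of two values of $w$.
\item Schneider and Thom~\cite{ST} proved that, for arbitrary $w\neq1$, each unitary matrix differs from a value of $w$ by a matrix of rank $o(n)$.
\end{enumerate}
For $w\in F''$, none of these solves the equation $w(g_1,\dots,g_k)=g$ exactly for a prescribed $g$, even if we are free to enlarge $g$ by an identity block.

We call the question with this extra freedom the \emph{stable} form of Larsen's question. It asks whether $w$ is surjective on
\[
  \SU(\infty)=\bigcup_{n\ge1}\SU(n),
\]
where the inclusions are $g\mapsto g\oplus 1$. We answer it for all words, with an identity block whose size is linear in the size of $g$. Write $\deg g=\rank(g-1)$ for the \emph{degree} of a matrix $g$.

\begin{theorem}\label{thm:degree}
For every nontrivial $w\in F$ there is a constant $C$ with the following property. If $g\in\SU(n)$ and $\deg g\le n/C$, then $g\in w(\SU(n))$.
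\end{theorem}

\begin{corollary}\label{cor:stable}
Every nontrivial word map is surjective on $\SU(\infty)$.
\end{corollary}

The constant must depend on $w$, since by Thom's theorem there is for each $n\geq 2$ a nontrivial word missing $\diag(-1,-1,1,\dots,1)\in\SU(n)$.

Theorem~\ref{thm:degree} comes from the fact that the image of a word map contains a large subgroup.

\begin{theorem}\label{thm:blocks}
For every nontrivial $w\in F$ there are positive integers $D$ and $M$ such that, for every $N\geq 1$ coprime to $M$, the set $w(\SU(DN))$ contains the block-diagonal subgroup
\[
  \SU(N)\times\cdots\times\SU(N)\qquad(D\text{ factors}).
\]
If $w\notin F''$ then we may take $D=1$.
\end{theorem}

The case $D=1$ is the theorem of Elkasapy and Thom. Our argument uses nothing about the unit circle except that it is a divisible group, so it also applies to algebraic groups in any characteristic.

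\begin{theorem}\label{thm:algebraic}
Let $w\in F$ be nontrivial. There is a constant $C$ such that, for every algebraically closed field $K$, every diagonalizable $g\in\SL_n(K)$ with $\deg g\le n/C$ lies in $w(\SL_n(K))$.
\end{theorem}

These results do not give the unstabilized equality \eqref{eq:larsen}. The method needs the eigenvalues of $g$ to fall into $D$ lists, each with product $1$, and a large identity block is what guarantees this.

Shalev has conjectured that a word which is not a proper power is surjective on all finite simple groups of sufficiently large rank (see~\cite{BGK,ST}). We do not decide that conjecture, but we show that its arithmetic analogue is false, even stably. By contrast, Avni and Meiri~\cite{AM} proved that every word has bounded width in $\SL_n(\Z)$ for large $n$.

\begin{theorem}\label{thm:integers}
For each odd prime $p$ there are a nontrivial two-variable word $w$, not a proper power, and a matrix $g\in\SL_2(\Z)$ such that
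\[
  g\oplus I_{n-2}\notin w(\SL_n(\Z/p^2\Z))\qquad(n\ge2).
\]
In particular $w$ is not surjective on $\SL_n(\Z)$ or $\SL_n(\Z_p)$ for any $n\ge2$.
\end{theorem}

Our solutions of $w(g_1,\dots,g_k)=g$ are monomial matrices. This approach goes back to Got\^o and to Elkasapy and Thom. Schneider and Thom expressed it in terms of the second cohomology of finite covers of the presentation complex of $\langle \xi_1,\dots,\xi_k\mid w\rangle$, and obtained their approximation theorem by making that cohomology small.

For an exact solution we must know precisely what the obstructions are. The main point of the paper is that we can determine them if the covers are taken from the group $F/R'$, where $R$ is a normal subgroup of finite index chosen so that $w\in R'\setminus R''$. The group ring of $F/R'$ has no zero divisors, and it has finite rank over a ring of Laurent polynomials. As a result, a single nonzero polynomial controls infinitely many covers at once.

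\subsection*{Reader's guide}
Section~\ref{sec:prelim} fixes notation and states the one substantial theorem that we quote. Section~\ref{sec:paths} translates the word equation for monomial matrices into a question about linear relations among closed paths in a graph. In Section~\ref{sec:quotient} we construct an infinite graph in which these paths satisfy no relations. In Section~\ref{sec:finite} we pass to finite quotients of that graph and describe the relations that appear. Theorems~\ref{thm:degree}, \ref{thm:blocks}, and~\ref{thm:algebraic} are deduced in Section~\ref{sec:values}. Theorem~\ref{thm:integers} is independent of the rest and is proved in Appendix~\ref{app:integers}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For a group $H$ we write $H'$ for the derived subgroup and $H''=(H')'$. For a set $X$ we write $\Z[X]$ for the free abelian group with basis $X$, and $r(x)$ for the coefficient of $x$ in $r\in\Z[X]$. Groups act on the left.

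\subsection{The matrix groups}\label{subsec:groups}
We treat two cases together:
\begin{enumerate}
\item $K=\C$, $A=\UU(1)$, and $G_n=\SU(n)$;
\item $K$ is algebraically closed, $A=K^\times$, and $G_n=\SL_n(K)$.
\end{enumerate}
In both cases $A$ is a divisible subgroup of $K^\times$ containing $-1$. Divisible abelian groups are injective. That is, a homomorphism to $A$ from a subgroup of an abelian group extends to the whole group.

The determinant of an $n\times n$ monomial matrix with nonzero entries in $A$ lies in $A$, so it has an $n$th root in $A$. Hence some scalar multiple of that matrix belongs to $G_n$. Multiplying the arguments by scalars does not change the value of a word in $F'$.

The set $w(G_n)$ is closed under conjugation in $G_n$. Moreover, if $g\in w(G_m)$ and $n\ge m$ then $g\oplus I_{n-m}\in w(G_n)$.

\subsection{Group rings}
We use the following case of the zero divisor conjecture.

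\begin{theorem}[Brown~\cite{brown}, Farkas--Snider~\cite{FS}]\label{thm:domain}
Let $\Gamma$ be a torsion-free group with a finitely generated abelian subgroup of finite index. Then $\Q[\Gamma]$, and hence $\Z[\Gamma]$, has no zero divisors.
\end{theorem}

\section{Monomial matrices and closed paths}\label{sec:paths}

\subsection{Paths}
Let $F$ act on a set $X$. The Schreier graph of the action has vertex set $X$ and edge set
\[
  E(X)=\{1,\dots,k\}\times X,
\]
where the edge $(i,x)$ runs from $x$ to $\xi_ix$. Reading a word $u$ from right to left gives a path from $x$ to $ux$. Let $[u,x]\in\Z[E(X)]$ be the sum of the edges on this path, each signed according to the direction in which it is crossed. Thus
\begin{align*}
  [\xi_i,x]&=(i,x),\\
  [\xi_i^{-1},x]&=-(i,\xi_i^{-1}x),\\
  [uv,x]&=[u,vx]+[v,x].
\end{align*}
Adjacent inverse letters contribute zero, so $[u,x]$ is well defined for $u\in F$. An $F$-equivariant map $\pi\colon X\to Y$ induces a map $\Z[E(X)]\to\Z[E(Y)]$, and this map sends $[u,x]$ to $[u,\pi(x)]$.

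Suppose that $w$ acts trivially on $X$, so that all the paths traced by $w$ are closed. Define the homomorphism
\[
  \partial_X\colon\Z[X]\to\Z[E(X)],\qquad x\mapsto[w,x].
\]
Its kernel is the group of linear relations among these closed paths.

\subsection{Prescribing the eigenvalues}
The next lemma is a version of the cohomological criterion in~\cite{ST}.

\begin{lemma}\label{lem:monomial}
Let $w\in F'$ act trivially on an $F$-set $X$ of size $n$. Let $d\colon X\to A$ satisfy
\begin{equation}\label{eq:condition}
  \prod_{x\in X}d(x)^{r(x)}=1\qquad(r\in\ker\partial_X).
\end{equation}
Then $\diag(d(x):x\in X)\in w(G_n)$.
\end{lemma}

\begin{proof}
Extend $d$ to a homomorphism $\Z[X]\to A$. By \eqref{eq:condition} it factors through the image of $\partial_X$. Since $A$ is injective, there is a homomorphism $a\colon\Z[E(X)]\to A$ such that
\[
  a([w,x])=d(x)\qquad(x\in X).
\]
Let $(e_x)$ be the standard basis of $K^X$, and define monomial matrices $g_1,\dots,g_k$ by
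\[
  g_ie_x=a(i,x)\,e_{\xi_ix}.
\]
Then $g_i^{-1}e_x=a(i,\xi_i^{-1}x)^{-1}e_{\xi_i^{-1}x}$. By induction on the length of $u\in F$,
\[
  u(g_1,\dots,g_k)\,e_x=a([u,x])\,e_{ux}.
\]
In particular $w(g_1,\dots,g_k)\,e_x=d(x)e_x$. Finally, rescale each $g_i$ so that it lies in $G_n$, as in Subsection~\ref{subsec:groups}.
\end{proof}

\section{A quotient in which the paths are independent}\label{sec:quotient}

In this section and the next, $w$ is a nontrivial element of $F'$.

\subsection{Choosing the quotient}

\begin{lemma}\label{lem:R}
There is a normal subgroup $R$ of finite index in $F$ such that $w\in R'\setminus R''$. If $w\notin F''$ we may take $R=F$.
\end{lemma}

\begin{proof}
The second statement is clear. For the first, let $R_0=F$ and let $R_{j+1}$ be the subgroup generated by the squares in $R_j$. Each $R_j$ is normal of finite index in $F$. A group of exponent $2$ is abelian, so $R_j'\le R_{j+1}$.

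Every homomorphism from $F$ to a finite $2$-group kills some $R_j$. Free groups are residually finite $2$-groups, so $\bigcap_jR_j=1$. Since $1\ne w\in R_0'$, there is therefore a largest $j$ with $w\in R_j'$. For this $j$ we have $R_j''\le R_{j+1}'$ and $w\notin R_{j+1}'$. Take $R=R_j$.
\end{proof}

Fix such an $R$, and put
\[
  \Gamma=F/R',\qquad L=R/R',\qquad D=[F:R].
\]
Since $R$ is a nontrivial free group of finite rank, $L$ is a nontrivial free abelian group of finite rank. It is normal of index $D$ in $\Gamma$. The following lemma is due to Higman~\cite{higman}; we recall the proof.

\begin{lemma}\label{lem:torsion-free}
The group $\Gamma$ is torsion-free.
\end{lemma}

\begin{proof}
Suppose $u\in F$ has finite order modulo $R'$, and let $H=\langle u,R\rangle$. Since $R'\le H'$, the image of $u$ in $H/H'$ has finite order. But $H$ is free, so $H/H'$ is torsion-free and $u\in H'$. As $H/R$ is cyclic we have $H'\le R$, so $u\in R$. Finally $R/R'$ is torsion-free, so $u\in R'$.
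\end{proof}

By Theorem~\ref{thm:domain}, $\Z[\Gamma]$ has no zero divisors.

\subsection{The determinant}
Let $F$ act on $\Gamma$ by left multiplication. Since $w\in R'$, it acts trivially. The Schreier graph of this action is the connected cover of the bouquet of $k$ circles corresponding to the subgroup $R'$. Its first homology group is therefore $R'/R''$, and the class of $u\in R'$ is the cycle $[u,1]$. Since $w\notin R''$,
\[
  [w,1]\ne0.
\]

Identify $\Z[E(\Gamma)]$ with $\Z[\Gamma]^k$ and write $[w,1]=(\alpha_1,\dots,\alpha_k)$. (Up to convention, the $\alpha_i$ are the images of the Fox derivatives of $w$~\cite{fox}.) After renumbering the generators we may assume that
\[
  \alpha:=\alpha_1\ne0.
\]
Right multiplication by $\gamma\in\Gamma$ is $F$-equivariant, so
\begin{equation}\label{eq:translate}
  [w,\gamma]=(\alpha_1\gamma,\dots,\alpha_k\gamma).
\end{equation}

Choose coset representatives $\gamma_1,\dots,\gamma_D$ for $L$ in $\Gamma$. They form a basis of $\Z[\Gamma]$ as a right $\Z[L]$-module. Left multiplication by $\alpha$ is an endomorphism of this module. Let $B=(B_{ij})$ be its matrix:
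\begin{equation}\label{eq:B}
  \alpha\gamma_j=\sum_{i=1}^D\gamma_iB_{ij},\qquad B_{ij}\in\Z[L].
\end{equation}

\begin{lemma}\label{lem:det}
The element $\det B\in\Z[L]$ is nonzero.
\end{lemma}

\begin{proof}
The ring $\Z[L]$ is a commutative domain. If $\det B=0$, then $B$ kills a nonzero vector over the field of fractions of $\Z[L]$. Clearing denominators, we get a nonzero $\beta\in\Z[\Gamma]$ with $\alpha\beta=0$. This is impossible, as $\alpha\ne0$ and $\Z[\Gamma]$ has no zero divisors.
\end{proof}

\section{Relations in finite quotients}\label{sec:finite}

We now replace $\Gamma$ by a finite $F$-set. Relations among the closed paths do appear, but only of a very restricted kind.

\begin{proposition}\label{prop:finite}
There is a positive integer $M$ with the following property. For every $N\geq1$ coprime to $M$ there is an $F$-set $X$ with a partition
\[
  X=X_1\sqcup\cdots\sqcup X_D,\qquad|X_j|=N,
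\]
such that
\begin{enumerate}
\item $w$ acts trivially on $X$;
\item for every $r\in\ker\partial_X$, the function $x\mapsto r(x)$ is constant on each $X_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a nonzero homomorphism $\phi\colon L\to\Z$ which is injective on the support of $\det B$. This is possible because the support is finite, so we need only avoid finitely many hyperplanes in $\operatorname{Hom}(L,\Z)$. After dividing $\phi$ by an integer we may assume that it is surjective. Fix $\tau\in L$ with $\phi(\tau)=1$.

Let $B(t)$ be the image of $B$ under the ring homomorphism
\[
  \Z[L]\to\Z[t^{\pm1}],\qquad\lambda\mapsto t^{\phi(\lambda)}\quad(\lambda\in L),
\]
and let $\Delta(t)=\det B(t)$. By Lemma~\ref{lem:det} and the choice of $\phi$, we have $\Delta(t)\ne0$. Let $M$ be the product of the orders of those complex roots of unity which are zeros of $\Delta$, with $M=1$ if there are none. If $N$ is coprime to $M$ then
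\begin{equation}\label{eq:nonvanishing}
  \Delta(\zeta)\ne0\qquad(\zeta\in\C,\ \zeta^N=1,\ \zeta\ne1).
\end{equation}

Fix such an $N$. Let $L_N=\phi^{-1}(N\Z)$, and let $X=\Gamma/L_N$ be the set of left cosets. (The subgroup $L_N$ need not be normal in $\Gamma$.) Then $X$ is the disjoint union of the sets
\[
  X_j=\{\gamma_j\tau^cL_N:0\le c<N\}\qquad(1\le j\le D),
\]
each of size $N$. The action of $F$ on $X$ factors through $\Gamma$, which proves (1).

The projection $\Gamma\to X$ is equivariant. Hence, by \eqref{eq:translate}, the first of the $k$ components of $\partial_X\colon\Z[X]\to\Z[X]^k$ is the action of $\alpha$ on $\Z[X]$. Identify $\Z[X]$ with the module of column vectors
\[
  \bigl(\Z[t]/(t^N-1)\bigr)^D
\]
by sending $\gamma_j\tau^cL_N$ to $t^c$ times the $j$th basis vector. For $\lambda\in L$ we have $\lambda\tau^cL_N=\tau^{\phi(\lambda)+c}L_N$, so by \eqref{eq:B} the element $\alpha$ acts as the matrix $B(t)$.

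Now let $r\in\ker\partial_X$, with coordinates $r_1(t),\dots,r_D(t)$. Then $B(t)r=0$. Multiplying by the adjugate of $B(t)$ gives
\[
  \Delta(t)\,r_j(t)\equiv0\pmod{t^N-1}\qquad(1\le j\le D).
\]
By \eqref{eq:nonvanishing}, $r_j(t)$ vanishes at every $N$th root of unity other than $1$. Its representative of degree less than $N$ is therefore a constant multiple of $1+t+\cdots+t^{N-1}$. This proves (2).
\end{proof}

\begin{remark}
Take $w=\xi_1^{-1}\xi_2^{-1}\xi_1\xi_2$ and $k=2$. Then $R=F$, $\Gamma=\Z^2$, and $\alpha=\xi_2-1$. With $\phi(\xi_2)=1$ we get $\Delta(t)=t-1$ and $D=M=1$. In this case Lemma~\ref{lem:monomial} gives Got\^o's theorem for $\SU(N)$.
\end{remark}

\section{Word values}\label{sec:values}

Let $w\in F$ be any nontrivial word, and let $A$ and $G_n$ be as in Subsection~\ref{subsec:groups}. If $w\in F'$, let $D$ and $M$ be as in Sections~\ref{sec:quotient} and~\ref{sec:finite}. Otherwise put $D=M=1$. In either case these integers depend only on $w$, and we may take $D=1$ if $w\notin F''$.

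\subsection{Block-diagonal elements}

\begin{proposition}\label{prop:blocks}
Let $N$ be coprime to $M$, and let $h_1,\dots,h_D\in G_N$ be diagonal. Then
\[
  h_1\oplus\cdots\oplus h_D\in w(G_{DN}).
\]
\end{proposition}

\begin{proof}
Suppose first that $w\notin F'$, so that some variable has exponent sum $e\ne0$ in $w$. Setting the other variables equal to $1$ shows that every $e$th power is a value of $w$. The diagonal subgroup of $G_N$ is isomorphic to the divisible group $A^{N-1}$, so $h_1$ is an $e$th power.

Now suppose that $w\in F'$, and let $X$ be as in Proposition~\ref{prop:finite}. Define $d\colon X\to A$ by listing the diagonal entries of $h_j$ along $X_j$. If $r\in\ker\partial_X$ then $r$ takes a constant value $c_j\in\Z$ on each $X_j$, so
\[
  \prod_{x\in X}d(x)^{r(x)}=\prod_{j=1}^D(\det h_j)^{c_j}=1.
\]
The result follows from Lemma~\ref{lem:monomial}.
\end{proof}

Every element of $\SU(N)^D$ is conjugate within that group to a diagonal matrix. Hence Proposition~\ref{prop:blocks} proves Theorem~\ref{thm:blocks}.

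\subsection{Elements of small degree}
We now prove Theorems~\ref{thm:degree} and~\ref{thm:algebraic}, with
\[
  C=DM.
\]
Let $g\in G_n$ be diagonalizable (in the unitary case this is automatic), and suppose that $m=\deg g\le n/C$. The identity is a value of every word, so we may assume $m\ge1$. Choose $N\equiv1\pmod M$ with
\[
  m\le N\le m+M-1.
\]
Then $N$ is coprime to $M$ and $N\le Mm$, so $DN\le Cm\le n$.

Exactly $m$ eigenvalues of $g$, counted with multiplicity, are different from $1$, and their product is $1$. Hence $g$ is conjugate in $G_n$ to $h\oplus I_{n-N}$ for some diagonal $h\in G_N$. Apply Proposition~\ref{prop:blocks} with $h_1=h$ and $h_2=\cdots=h_D=I_N$. This gives
\[
  h\oplus I_{(D-1)N}\in w(G_{DN}).
\]
Adding an identity block of size $n-DN$ and conjugating, we find that $g\in w(G_n)$. This proves both theorems.

Finally, if $g\in\SU(m)$ then $g\oplus I_{(C-1)m}\in\SU(Cm)$ has degree at most $m$, so it is a value of $w$. This proves Corollary~\ref{cor:stable}.

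\appendix

\section{Failure of the analogous statement for $\SL_n(\Z)$}\label{app:integers}

Here we prove Theorem~\ref{thm:integers}. We start from the relator of Baumslag's one-relator group whose finite quotients are all cyclic~\cite{baumslag}, and replace one generator by its $p$th power. The device of substituting words into this relator is due to Baumslag, Miller, and Troeger~\cite{BMT}.

\subsection{The word}
Write $x^y=y^{-1}xy$. Let $p$ be an odd prime, and define
\[
  w(a,b)=x^sx^{-2},\qquad\text{where }x=a^p\text{ and }s=x^b.
\]
Explicitly,
\[
  w=b^{-1}a^{-p}\,b\,a^{p}\,b^{-1}a^{p}\,b\,a^{-2p}.
\]
This word is cyclically reduced, and exactly one of its eight cyclic syllables is equal to $a^{-2p}$. Hence it is not a proper power.

The following lemma is the standard argument behind Baumslag's example.

\begin{lemma}\label{lem:baumslag}
Let $x$ and $s$ be conjugate elements of a finite group. If $x^s=x^2$ then $x=1$.
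\end{lemma}

\begin{proof}
Let $e$ be the common order of $x$ and $s$. Conjugating $e$ times by $s$ gives $x=x^{2^e}$, so $e$ divides $2^e-1$. Suppose $e>1$, and let $q$ be its least prime factor. Then $q$ is odd, and the order of $2$ modulo $q$ divides $\gcd(e,q-1)=1$. This is absurd.
\end{proof}

\begin{lemma}\label{lem:power}
Let $a,b\in\GL_n(\Z/p^2\Z)$. If $w(a,b)\equiv1\pmod p$, then $w(a,b)=a^{-p}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:baumslag} in $\GL_n(\F_p)$, we have $x\equiv1\pmod p$, and so also $s\equiv1\pmod p$. The kernel of $\GL_n(\Z/p^2\Z)\to\GL_n(\F_p)$ is abelian. Hence $x^s=x$ and $w(a,b)=x^{-1}=a^{-p}$.
\end{proof}

\subsection{The missing value}

\begin{lemma}\label{lem:nonpower}
Let $n\ge2$ and $Y=\diag(1,-1,0,\dots,0)$. Then $1+pY$ is not a $p$th power in $\GL_n(\Z/p^2\Z)$.
\end{lemma}

\begin{proof}
Suppose $h^p=1+pY$. Then $h$ commutes with $1+pY$, so $h$ commutes with $Y$ modulo $p$. Since $p$ is odd, the first diagonal entry of $Y$ differs modulo $p$ from all the others. It follows that
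\[
  h_{1j}\equiv h_{j1}\equiv0\pmod p\qquad(j>1).
\]
Matrices satisfying these congruences are closed under multiplication, and on such matrices the top left entry is multiplicative modulo $p^2$. Hence
\[
  h_{11}^p\equiv1+p\pmod{p^2}.
\]
By Fermat's little theorem $h_{11}\equiv1\pmod p$. But then $h_{11}^p\equiv1\pmod{p^2}$, a contradiction.
\end{proof}

To finish, take
\[
  g=\begin{pmatrix}1+p&p^2\\-p^2&1-p+p^2-p^3\end{pmatrix}.
\]
Its determinant is $(1-p^4)+p^4=1$, and $g\oplus I_{n-2}\equiv1+pY\pmod{p^2}$. If this element were a value of $w$ modulo $p^2$, it would be a $p$th power by Lemma~\ref{lem:power}, contrary to Lemma~\ref{lem:nonpower}. A solution over $\Z$ or $\Z_p$ would reduce to a solution modulo $p^2$, so Theorem~\ref{thm:integers} follows.

\end{document}
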